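# THIN BASES FOR INTERVALS AND CYCLIC GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct small sets whose pairwise sums, or pairwise differences, cover an interval or a cyclic group. First we prove that infinitely many groups $\mathbf Z/n$ have an additive basis with $(\sqrt2+o(1))\sqrt n$ elements, the least number that counting allows. Second we prove that the least size of an additive basis for $\{0,\dots,n\}$ is asymptotic to a constant times $\sqrt n$, and that the constant is given by a variational problem for measures. Third we prove the corresponding formulas for difference bases, restricted and unrestricted. Finally, we bound all three constants by $\sqrt{8/\pi}=1.595\ldots$. In particular, Wichmann's rulers are not asymptotically optimal.

## 1. Introduction

Let $n$ be a positive integer. Denote by $s(n)$ the least size of a set $A$ of nonnegative integers such that $A+A$ contains $0,1,\dots,n$. Denote by $d(n)$ the least size of a set $A$ of integers such that $A-A$ contains $0,1,\dots,n$. Denote by $r(n)$ the latter minimum when $A$ must lie in $[0,n]$; such an $A$ is called a *restricted difference basis*, or a *sparse ruler*. All three functions have order $\sqrt n$, and it is a classical problem to find the constants.

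Rohrbach [17] raised the problem for sums in 1937, and conjectured that $s(n)^2/n$ tends to $4$. Hämmerer and Hofmeister [9] disproved the conjecture. Mrose [15] lowered the upper limit to $7/2$, and Kohonen [11] to $294/85=3.458\ldots$. On the other side, Yu [21] proved that the lower limit is at least $2.181$. As far as we know, even the existence of the limit has remained open.

For differences, the limits exist, by Rédei and Rényi [16] and by Erdős and Gál [6]. Leech [13] proved that $\lim d(n)^2/n\ge2.434$, and Bernshteyn and Tait [2] showed that his bound is not sharp. The best upper bounds known to us are Golay's $2.6571$ for $d(n)^2/n$ and Wichmann's $3$ for $r(n)^2/n$; see [7] and [20]. Wichmann's rulers have often been conjectured to be optimal.

Each problem has a continuous relaxation. Given a finite positive measure $\mu$ on $\mathbf R$, denote its mass by $\|\mu\|$, and denote by $\mu^\pm$ the image of $\mu\times\mu$ under the map $(x,x')\mapsto x\pm x'$. Let $\lambda$ be Lebesgue measure on $[0,1]$, and set
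$$
\begin{aligned}
c_s&:=\inf\{\|\mu\| : \operatorname{Supp}\mu\subset[0,1],\ \mu^+\ge2\lambda\},\\
c_r&:=\inf\{\|\mu\| : \operatorname{Supp}\mu\subset[0,1],\ \mu^-\ge\lambda\},\\
c_d&:=\inf\{\|\mu\| : \operatorname{Supp}\mu\text{ compact},\ \mu^-\ge\lambda\}.
\end{aligned}
$$
Our main result, Theorem (6.2), asserts that the relaxation loses nothing:
$$s(n)\sim c_s\sqrt n,\qquad r(n)\sim c_r\sqrt n,\qquad d(n)\sim c_d\sqrt n.$$
Corollary (6.3) then improves all three upper bounds to $8/\pi=2.546\ldots$. The resulting ranges are as follows.

| limit of | known lower bound | previous upper bound | new upper bound |
|---|---|---|---|
| $s(n)^2/n$ | $2.181$ | $3.459$ | $2.547$ |
| $r(n)^2/n$ | $2.434$ | $3$ | $2.547$ |
| $d(n)^2/n$ | $2.434$ | $2.658$ | $2.547$ |

Formulas of this kind were known when the number of representations is allowed to grow. Cilleruelo, Ruzsa, and Vinuesa [4] proved one for generalized Sidon sets. Kravitz [12] proved one for sets in which each difference occurs at least $g$ times, in the limit $g\to\infty$. Here we have $g=1$, and a random choice no longer suffices.

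The first step concerns cyclic groups. If $A+A=\mathbf Z/n$, then $|A|\ge\sqrt{2n}-1$. Problem 33 in Green's list [8] asks whether $|A|=(\sqrt2+o(1))\sqrt n$ is possible for infinitely many $n$. The constant $\sqrt3$ was reached for all large $n$ by Jia and Shen [10], and the constant $\sqrt{8/3}$ for special $n$ by Bevan, Erskine, and Lewis [3]. Theorem (4.4) answers the question in the affirmative.

Both theorems rest on Theorem (4.2), which says roughly this. Consider a graph made of $O(K)$ edge-disjoint matchings, each with $K$ edges. Then there is a cyclic group $G$, and at each vertex $i$ a subset $X_i$ with about $\sqrt{|G|/K}$ elements, such that the $K$ sumsets $X_i+X_j$ along any one of the matchings nearly cover $G$.

The closest earlier work is the recent preprint [22] on binary covering codes. For each $R$, its Section 4 produces $m$ binary vectors whose $R$-fold sums nearly cover a space of about $m^R/R!$ elements. Its key device is to assign, to disjoint sets of blocks, the lines through the origin of a plane $\mathbf F_q^2$. These lines nearly partition the plane, and yet any two of them span it. We use this device too. But it needs many planes, and a cyclic group contains none.

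In outline, we get around this difficulty as follows. Two digits of an integer imitate a plane, except that one digit carries into the other. We therefore attach a label to each summand. At one end of an edge, the label determines the approximate value of the digit that causes the carry. The other end can then predict the carry from the sum of the two labels, and cancel it. Each value of the sum of the labels gets its own plane, over its own prime field, so that all these planes fit into the same two digits.

The sets so obtained are far too large, as they have many parameters that a given edge does not need. So we thin them. A further cyclic factor lets each edge vary the parameters it needs, and freezes the rest.

We do not evaluate $c_s$, $c_r$, or $c_d$ in closed form, and we treat only sums of two terms. Also, we reach the constant $\sqrt2$ only for special $n$. For an arbitrary cyclic group, we get $\sqrt{8/\pi}$.

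Section 2 develops the thinning procedure, and Section 3 imitates a pencil of lines inside a cyclic group. Section 4 combines the two, and treats cyclic groups. Section 5 passes from measures to subsets of intervals, and Section 6 identifies and bounds the three constants.

Throughout, $[m]$ stands for $\{0,\dots,m-1\}$, and $\langle x\rangle_m$ for the residue of $x$ in $[m]$. A statement containing $\pm$ is asserted for each of the two signs, and $\mp$ denotes the opposite sign.

## 2. Thinning

**(2.1)** *Slices.* By a *graph*, we mean a finite simple graph in which each edge has been given a direction; an edge is written $e=(i,j)$. Suppose that each vertex $i$ has finitely many *variables*, each ranging over a nonempty finite set. Let $\Omega_i$ be the product of these sets.

Suppose also that, for each edge $e=(i,j)$, some of the variables of $i$ and some of those of $j$ are declared to be *moved* by $e$. A *slice* of $e$ is a subset of $\Omega_i\times\Omega_j$ obtained by fixing, in any way, all the variables that $e$ does not move. A slice is thus the product of a subset of $\Omega_i$ and a subset of $\Omega_j$. Their sizes $a_e$ and $a'_e$ depend only on $e$. We'll call $(a_e+1)(a'_e+1)$ the *cost* of $e$.

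**Lemma (2.2).** *Let $a$, $a'$, $P$ be positive integers with $P\ge(a+1)(a'+1)$. Then there are maps $\varphi\colon\mathbf Z/P\to[a]$ and $\varphi'\colon\mathbf Z/P\to[a']$ such that, for all $u$ and $u'$, the map*
$$d\mapsto\bigl(\varphi(u+d),\,\varphi'(u'\mp d)\bigr)$$
*carries $\mathbf Z/P$ onto $[a]\times[a']$.*

**Proof.** By symmetry, we may assume $a\le a'$. Then $P\ge a^2$, so $P$ is a sum of terms each equal to $a$ or $a+1$. Cut the cycle $\mathbf Z/P$ into arcs of these lengths. On the first $a$ points of each arc, let $\varphi$ take the values $0,\dots,a-1$ in order; elsewhere, define it arbitrarily. Then $\varphi$ takes every value on any $a+1$ consecutive points.

Next, choose $a'$ disjoint arcs of length $a+1$, and let $\varphi'$ take the constant values $0,\dots,a'-1$ on them. The $d$ for which $u'\mp d$ lies in a given one of these arcs are $a+1$ consecutive residues. The assertion follows.

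The next construction places blocks along lines of distinct slopes, as do those of Mrose [15] and Davydov [5].

**Proposition (2.3).** *Given $N$ and $\varepsilon>0$, there is a number $P_0$ with the following property. In the setup of* (2.1), *assume that there are $N$ vertices and that every edge has cost at most $P$, where $P\ge P_0$. Then, for every large enough prime $p$, there are finite sets $U_i$ and maps*
$$h_i\colon U_i\to\mathbf Z\quad\text{and}\quad\omega_i\colon U_i\to\Omega_i$$
*such that the following statements hold.*

(1) *We have $|U_i|\le(1+\varepsilon)p\sqrt P$ and $|h_i|\le2p^2$.*

(2) *Given an edge $e=(i,j)$ and an integer $z$, there is an integer $z'\equiv z\pmod{p^2}$ such that the set*
$$\bigl\{(\omega_i(\mathbf u),\omega_j(\mathbf u')) : h_i(\mathbf u)\pm h_j(\mathbf u')=z'\bigr\}$$
*contains a slice of $e$.*

**Proof.** Set $\rho:=\lceil\sqrt{(1+\varepsilon)P}\,\rceil$. If $P_0$ is large, then $\rho<(1+\varepsilon)\sqrt P$. Moreover, by the prime number theorem, we can assign to the edges $e$ distinct primes $P_e$ between $P$ and $(1+\varepsilon)P$.

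By the Chinese remainder theorem, there are distinct positive integers $s_l$, one for each vertex $l$, such that $s_l\equiv0\pmod{P_e}$ if $l$ lies on $e$, and $s_l\equiv1\pmod{P_e}$ if not. Given further integers $n_l$, set
$$b_{ij}:=n_i\prod_{l\ne i,j}(s_i-s_l)\quad\text{and}\quad \eta_i:=n_i\prod_{l\ne i}(s_i-s_l).$$
Then $\eta_i=b_{ij}(s_i-s_j)$ for all $j\ne i$.

If $e=(i,j)$, then the products in $b_{ij}$ and $b_{ji}$ are units modulo $P_e$. So we can choose the $n_l$ so that, for every edge $e=(i,j)$,
$$b_{ij}\equiv1,\quad b_{ji}\equiv\rho,\quad\text{and}\quad n_l\equiv0\text{ for }l\ne i,j\pmod{P_e}.\tag{2.3.1}$$
Then also
$$b_{ij}\equiv b_{ji}\equiv0\pmod{P_f}\quad\text{for every edge }f\ne e.\tag{2.3.2}$$
Indeed, if $i$ is not on $f$, then $P_f$ divides $n_i$. If $f$ joins $i$ to $l$, then $l\ne j$, and $P_f$ divides the factor $s_i-s_l$ of $b_{ij}$. The same argument applies to $b_{ji}$.

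Set $M:=\prod_{i<j}|s_i-s_j|$. Let $B$ be a large integer, independent of $p$, and let $p$ exceed $B$, $M$, and all the $s_i$. Let $U_i$ be the set of triples of integers $(u,c,y)$ such that
$$-B\le u,y<p+B,\qquad c\in[\rho],\qquad y\equiv s_iu+\eta_ic\pmod p.$$
Set $h_i(u,c,y):=Mu+py$.

For each $c$, there are $p$ triples with $u,y\in[p]$. Each of the $2B$ other values of $u$ allows at most three values of $y$, and vice versa. Hence $|U_i|\le\rho(p+12B)$. Thus (1) holds for large $p$.

To define $\omega_i$, make the range of each variable into a cyclic group. Then $\Omega_i$ is an abelian group, and the variables moved by an edge $e$ at $i$ form a subgroup $\Omega_{i,e}$. For $e=(i,j)$, the slices are the cosets of $\Omega_{i,e}\times\Omega_{j,e}$. Lemma (2.2) provides maps $\varphi_{i,e}$ and $\varphi_{j,e}$ from $\mathbf Z/P_e$ to these two subgroups. Set
$$\omega_i(u,c,y):=\sum_{e\ni i}\varphi_{i,e}(u\bmod P_e).$$

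To prove (2), we first find one representation of $z$. Write $z\equiv Mx+p\zeta\pmod{p^2}$ with $x\in[p]$. Choose $u_0\in[p]$ such that
$$(s_i-s_j)u_0+s_jx\equiv\zeta\pmod p.$$
Choose $u_0'\in[p]$ such that $u_0\pm u_0'=x+\iota p$ for some integer $\iota$; then $|\iota|\le1$. Set
$$u:=u_0-\frac{\iota M}{s_i-s_j},\quad u':=u_0'\pm\frac{\iota M}{s_i-s_j},\quad y:=\langle s_iu\rangle_p,\quad y':=\langle s_ju'\rangle_p.$$
Then $u\pm u'=x+\iota p$. Furthermore,
$$y\pm y'\equiv(s_i-s_j)u+s_jx\equiv\zeta-\iota M\pmod p.$$
Hence the integer $z':=M(u\pm u')+p(y\pm y')$ is congruent to $z$ modulo $p^2$.

We now vary this representation. Given $c,c'\in[\rho]$, set
$$d:=-b_{ij}c\pm b_{ji}c'.$$
Then $(s_i-s_j)d=-\eta_ic\mp\eta_jc'$. So we may set
$$d':=s_id+\eta_ic=s_jd\mp\eta_jc'.$$
Both $d$ and $d'$ are bounded independently of $p$. Therefore, if $B$ is large enough, then
$$(u+d,\,c,\,y+d')\in U_i\quad\text{and}\quad(u'\mp d,\,c',\,y'\mp d')\in U_j.$$
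On this pair, $h_i\pm h_j$ again takes the value $z'$.

By (2.3.1), we have $d\equiv-c\pm\rho c'\pmod{P_e}$. The right side runs through $\rho^2$ consecutive integers, so $d$ runs through all of $\mathbf Z/P_e$. By (2.3.2), the terms of $\omega_i$ and $\omega_j$ belonging to the other edges stay constant. So, by Lemma (2.2), the pair $(\omega_i,\omega_j)$ runs through a full coset of $\Omega_{i,e}\times\Omega_{j,e}$. Thus (2) holds.

## 3. Pencils

**(3.1)** *The group.* Fix an integer $K\ge1$, a prime $L>K$, and an integer $R\ge9$. For each $g\in\mathbf Z/L$, fix a prime $q_g>KL$, and assume that these $L$ primes are distinct. Let $q_*$ be the smallest of them, and set
$$D:=\prod_gq_g,\qquad T:=RL-1,\qquad E:=\mathbf Z/L\times\mathbf Z/TD^2.$$
Every element of $E$ can be written uniquely in the form
$$(g,\ w^*+D\tau^*+DTy^*)\quad\text{with }w^*\in[D],\ \tau^*\in[T],\ y^*\in\mathbf Z/D.\tag{3.1.1}$$

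For $k\in[K]$, let $Z_k$ be the set of elements (3.1.1) such that $R+5\le\tau^*<T-R-2$ and such that, modulo $q_g$,
$$w^*\not\equiv0\quad\text{and}\quad y^*\equiv(kL+\alpha)w^*\text{ for some }\alpha\in[L].$$
So the first coordinate $g$ selects a plane $\mathbf F_{q_g}^2$, and $Z_k$ takes $L$ lines in that plane.

The sets $Z_k$ are disjoint. The condition on $\tau^*$ excludes a proportion $(2R+7)/T$, which is at most $3/L$. Hence, if $q_g\le(1+\varepsilon)KL$ for all $g$, then
$$\Bigl|\bigcup_kZ_k\Bigr|\ge\Bigl(1-\varepsilon-\frac4L\Bigr)|E|.\tag{3.1.2}$$

**(3.2)** *Heads and tails.* For each $k\in[K]$, we define two families of points of $E$, the *head* and the *tail* of *index* $k$. Both have the variables
$$\alpha\in[L],\qquad r\in[R+4],\qquad w\in[D],$$
and the head has one more variable, $\beta\in[L]$. In both cases, the point is
$$\bigl(\alpha,\ w+D(Rt+r)+DTy\bigr),$$
where $t\in[L]$ and $y\in\mathbf Z/D$ are given by the formulas below.

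For the tail, set
$$t:=\langle k\alpha\rangle_L\quad\text{and}\quad y\equiv\bigl(kL+\langle g\mp\alpha\rangle_L\bigr)w\pmod{q_g}\quad\text{for all }g.$$
For the head, set
$$t:=\langle k\alpha+\beta\rangle_L\quad\text{and}\quad y\equiv(kL+\alpha)w-\iota_g\pmod{q_g}\quad\text{for all }g,$$
where
$$\iota_g:=\Bigl\lfloor\frac{t\pm\langle\pm k(g-\alpha)\rangle_L}{L}\Bigr\rfloor.$$
The number $\iota_g$ is the predicted carry. It does not depend on $r$ or $w$.

Thus, once $\alpha$ and $\beta$ are fixed, $y$ is an affine function of $w$ modulo each $q_g$. We'll call the coefficient of $w$ the *slope at $g$*. It lies in $kL+[L]$. Since $q_g>KL$, distinct slopes remain distinct modulo $q_g$.

We'll need to freeze one piece of $w$. Set
$$\gamma(w):=\sum_g\langle w\rangle_{q_g}\bmod q_*.$$
Since $q_*$ is one of the $q_g$, the function $\gamma$ takes each value exactly $D/q_*$ times. So we may regard $w$ as a pair of variables $(\gamma,\bar w)$, ranging over sets of sizes $q_*$ and $D/q_*$. To move $w$ means to move both.

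Finally, take two points, each from a head or a tail, and mark the data of the second with primes. Write
$$t\pm t'=t^*+\iota L\quad\text{and}\quad w\pm w'=w^*+\kappa D\quad\text{with }t^*\in[L],\ w^*\in[D].$$
Then $|\iota|,|\kappa|\le1$. Since $RL=T+1$, the sum or difference of the two points is equal to
$$\bigl(\alpha\pm\alpha',\ \ w^*+D(Rt^*+r\pm r'+\iota+\kappa)+DT(y\pm y'+\iota)\bigr).\tag{3.2.1}$$

**Lemma (3.3).** *Take two families, each a head or a tail, of distinct indices $k$ and $k'$. Move $\alpha$, $r$, $w$ in the first, move $\alpha'$, $w'$ in the second, and fix the other variables arbitrarily. Then the element* (3.2.1) *takes every value in $E$.*

**Proof.** Write the given element in the form (3.1.1). We may change $\tau^*$ by a multiple of $T$, and change $y^*$ to compensate. So we may assume that
$$\tau^*\mp r'=Rt^*+r^*\quad\text{with }t^*\in[L]\text{ and }2\le r^*\le R+1.\tag{3.3.1}$$

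The congruences $\alpha\pm\alpha'\equiv g$ and $t\pm t'\equiv t^*$ modulo $L$ form a linear system in $\alpha$ and $\alpha'$. Its determinant is $\pm(k'-k)$, which is nonzero modulo $L$. Solve the system. Then $\iota$ and all the slopes are determined.

Modulo each prime factor of $D$, consider the congruences
$$w\pm w'\equiv w^*\quad\text{and}\quad y\pm y'+\iota\equiv y^*.\tag{3.3.2}$$
They form a linear system in $w$ and $w'$. It is solvable because the two slopes differ, as $k\ne k'$. The Chinese remainder theorem now yields $w,w'\in[D]$, and they determine $\kappa$.

Set $r:=r^*-\iota-\kappa$. Then $r\in[R+4]$, and the choice of $r$ does not affect $t$ or $y$. So (3.2.1) is the given element.

**Lemma (3.4).** *Take first the head, and second the tail, of the same index $k$. Fix $\gamma$ in the head and $r'$ in the tail arbitrarily, and move all the other variables. Then the element* (3.2.1) *takes every value in $Z_k$.*

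**Proof.** Write the given element of $Z_k$ in the form (3.1.1). The bounds on $\tau^*$ give $0\le\tau^*\mp r'-2<RL$. So (3.3.1) holds with no change in $\tau^*$ or $y^*$.

Let $\alpha\in[L]$ satisfy $y^*\equiv(kL+\alpha)w^*\pmod{q_g}$. Set $\alpha':=\langle\pm(g-\alpha)\rangle_L$, so that $\alpha\pm\alpha'\equiv g\pmod L$. Choose $\beta$ so that $t\pm t'\equiv t^*\pmod L$. Since $t'=\langle\pm k(g-\alpha)\rangle_L$, we get
$$\iota=\Bigl\lfloor\frac{t\pm t'}L\Bigr\rfloor=\iota_g.\tag{3.4.1}$$

At any $f\in\mathbf Z/L$, the two slopes are $kL+\alpha$ and $kL+\langle f\mp\alpha'\rangle_L$. They are equal just when $f=g$. So, for $f\ne g$, we can solve (3.3.2) modulo $q_f$.

The residue of $w$ modulo $q_g$ is still free. Since $q_g\ge q_*$, we can choose it so that $\gamma(w)$ has the prescribed value. Then choose $w'$ modulo $q_g$ so that $w\pm w'\equiv w^*$. By (3.4.1),
$$y\pm y'+\iota\equiv(kL+\alpha)(w\pm w')-\iota_g+\iota\equiv y^*\pmod{q_g}.$$
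Thus (3.3.2) holds modulo $D$. Set $r:=r^*-\iota-\kappa$ as before. Then (3.2.1) is the given element.

**(3.5)** *The count.* Set $\theta:=(R+4)/(R-1)$, and note that $|E|\ge L^2(R-1)D^2$. In Lemma (3.3), the number of joint values of the moved variables is
$$L^2(R+4)D^2\le\theta|E|.$$
In Lemma (3.4), since $q_*>KL$, that number is
$$L^3(R+4)D^2/q_*\le\theta|E|/K.$$

## 4. Cyclic groups

**Lemma (4.1).** *Let $C>0$ and $0<\varepsilon\le1$. Let $K$ be large enough, and let $V\le CK$. Then there are primes $L_v$ for $v\in[V]$, and primes $q_{v,g}$ for $g\in\mathbf Z/L_v$, all distinct and greater than $K^2$, such that*
$$KL_v<q_{v,g}\le(1+\varepsilon)KL_v.$$

**Proof.** For each integer $j$ with $\log_2K\le j\le\sqrt K$, form the intervals
$$I_j:=\bigl(4^j,\ (1+\tfrac\varepsilon2)4^j\bigr]\quad\text{and}\quad I'_j:=\bigl((1+\tfrac\varepsilon2)K4^j,\ (1+\varepsilon)K4^j\bigr].$$
The $I_j$ are disjoint, and so are the $I_j'$. Any $L\in I_j$ and $q\in I'_j$ exceed $K^2$ and satisfy $KL<q\le(1+\varepsilon)KL$.

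By the prime number theorem, $I_j$ contains more than $CK$ primes. Since $\log(2K4^j)\le4j$, the interval $I'_j$ contains at least $\varepsilon K4^j/(16j)$ primes.

The sum of the numbers $\lfloor\varepsilon K/(64j)\rfloor$ over our range of $j$ has order $K\log K$, so it exceeds $CK$. Hence we can distribute the indices $v$ among the $j$ so that $j$ receives at most $\varepsilon K/(64j)$ of them. For the indices given to $j$, choose distinct primes $L_v\in I_j$.

As $L_v\le2\cdot4^j$, these indices require at most $\varepsilon K4^j/(32j)$ primes from $I_j'$. At least as many primes are left over, so more than $CK$. Therefore we can choose the $q_{v,g}$ and avoid all the $L_v$.

**Theorem (4.2).** *Let $C>0$ and $0<\varepsilon\le1$, and let $K$ be large enough. Consider a graph that is the edge-disjoint union of at most $CK$ matchings $\mathcal M_v$, each with $K$ edges. Then there are an integer $Q$ with no prime factor up to $K^2$, and sets $Z^v\subset\mathbf Z/Q$ with $|Z^v|\ge(1-\varepsilon)Q$, that have the following property.*

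*For every large enough prime $p$, there is at each vertex $i$ a set $X_i\subset\mathbf Z/Qp^2$ such that*
$$|X_i|\le(1+\varepsilon)\sqrt{Qp^2/K}$$
*and such that, for every $v$, the union*
$$\bigcup_{(i,j)\in\mathcal M_v}(X_i\pm X_j)$$
*contains the preimage of $Z^v$.*

**Proof.** Set $\varepsilon':=\varepsilon/10$, and choose primes by Lemma (4.1) with $\varepsilon'$ in place of $\varepsilon$. For each $v$, form the group $E_v$ of (3.1) from $L_v$, the $q_{v,g}$, and an integer $R_v$.

Choose the $R_v$ one after another. Let $R_v$ be a large multiple of $(K^2)!$, of all the chosen primes, and of the earlier numbers $T_{v'}$. Then $T_v=R_vL_v-1$ is prime to each of these numbers. So the orders of all the cyclic factors of all the $E_v$ are pairwise coprime. Hence $\prod E_v$ is cyclic. Denote its order by $Q$, and identify it with $\mathbf Z/Q$.

Let $Z^v$ be the set of elements whose component in $E_v$ lies in $\bigcup_kZ_k$. Then $|Z^v|\ge(1-\varepsilon)Q$ by (3.1.2).

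For each $v$, number the edges of $\mathcal M_v$ by $k\in[K]$. If the $k$th edge is $(i,j)$, then give $i$ the variables of the head of index $k$ in $E_v$, and give $j$ those of the tail. Give each vertex missed by $\mathcal M_v$ a single variable ranging over $E_v$. Doing so for all $v$, we obtain sets $\Omega_i$ as in (2.1), and maps $\Phi_i\colon\Omega_i\to\prod E_v$.

Let $e=(i,j)$ be the $k$th edge of $\mathcal M_v$. For each $v'$, we specify which of the variables belonging to $E_{v'}$ are moved by $e$.

(a) If $v'=v$, then move those named in Lemma (3.4).

(b) If $v'\ne v$ and $\mathcal M_{v'}$ misses $i$ or $j$, then move the single variable of one missed vertex, and nothing else.

(c) If $v'\ne v$ and $\mathcal M_{v'}$ meets both $i$ and $j$, then it meets them in different edges, because the matchings are edge-disjoint. So the two indices differ. Move the variables named in Lemma (3.3).

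By the two lemmas, the image under $\Phi_i\pm\Phi_j$ of every slice of $e$ contains
$$Z_k\times\prod_{v'\ne v}E_{v'}.\tag{4.2.1}$$
By (a), we have $a_e,a'_e\ge L_v>K$. So, by (3.5), the cost of $e$ is at most
$$\Bigl(1+\frac1K\Bigr)^2\,\frac QK\,\prod_{v'}\frac{R_{v'}+4}{R_{v'}-1}.$$
If $K$ and the $R_{v'}$ are large, then this number is at most $P:=(1+\varepsilon')Q/K$. Moreover, $P$ then exceeds the bound $P_0$ that Proposition (2.3) attaches to $\varepsilon'$ and the number of vertices.

Apply that proposition with a large prime $p$ not dividing $Q$. In $\mathbf Z/Q\times\mathbf Z/p^2=\mathbf Z/Qp^2$, set
$$X_i:=\bigl\{\bigl(\Phi_i(\omega_i(\mathbf u)),\ h_i(\mathbf u)\bmod p^2\bigr):\mathbf u\in U_i\bigr\}.$$
Part (1) of the proposition gives the bound on $|X_i|$. By Part (2), the set $X_i\pm X_j$ contains the product of (4.2.1) and $\mathbf Z/p^2$. Taking the union over $k$, we obtain the assertion.

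**Lemma (4.3).** *Let $H$ be a set of integers in $[0,n]$ that is the union of $t$ arithmetic progressions with the same difference. Then there are sets $Y$ and $Y'$ of integers in $[0,n]$, each of size at most $\sqrt{|H|}+t+1$, such that $H\subset Y\pm Y'$.*

**Proof.** Let $m$ be the common difference. We may assume that $H$ is nonempty and, after merging, that the progressions are disjoint. Set $y:=\lceil\sqrt{|H|}\,\rceil$. Cut the progressions into at most $|H|/y+t$ pieces, each with at most $y$ terms.

For the plus sign, let $Y$ consist of the least terms of the pieces; for the minus sign, of the greatest terms. Let $Y'$ consist of those numbers among $0,m,\dots,(y-1)m$ that are at most $n$. These sets have the required properties.

**Theorem (4.4).** *Given $\varepsilon>0$, there is an integer $m$ with the following property. For every large enough prime $p$, setting $n:=mp^2$, there is a set $A\subset\mathbf Z/n$ such that*
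$$A+A=\mathbf Z/n\quad\text{and}\quad|A|\le(\sqrt2+\varepsilon)\sqrt n.$$

**Proof.** Let $\varepsilon'$ be small and $K$ be large, and set $N:=2K+1$. Take the complete graph on $\mathbf Z/N$, directed in any way. For $v\in\mathbf Z/N$, let $\mathcal M_v$ consist of the edges $(i,j)$ with $i+j=v$. Then $\mathcal M_v$ is a matching with $K$ edges.

Apply Theorem (4.2) with $C:=3$, with $\varepsilon'$, and with the plus sign. Since $N\le K^2$, it is prime to $Q$. Set $m:=NQ$. Then $\mathbf Z/n=\mathbf Z/N\times\mathbf Z/Qp^2$. Let $A_0$ be the union of the sets $\{i\}\times X_i$. Then
$$|A_0|\le(1+\varepsilon')N\sqrt{Qp^2/K}=(1+\varepsilon')\sqrt{(2+1/K)\,n}.$$

The complement of $A_0+A_0$ lies in at most $\varepsilon'm$ residue classes modulo $m$. By Lemma (4.3), we can cover these classes by adjoining at most $2\sqrt{\varepsilon'n}+2m+2$ elements. The theorem follows.

**Corollary (4.5).** *The largest cyclic group with an additive basis of $k$ elements has order $(\frac12+o(1))k^2$. The largest circulant digraph of out-degree $k$ and diameter $2$ has $(\frac12+o(1))k^2$ vertices.*

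**Proof.** Counting pairs gives the upper bounds. Theorem (4.4) gives the lower bounds, because the ratio of consecutive primes tends to $1$.

## 5. Intervals

**(5.1)** *Admissible measures.* Set $J:=[0,1]$ for the plus sign, and $J:=[-1,1]$ for the minus sign. Fix a real number $b\ge1$. We'll call a finite positive measure $\mu$ on $[0,b]$ *admissible* if $\mu^\pm\ge\lambda$. Since $\mu^-$ is symmetric, this condition says that $\mu^\pm$ dominates Lebesgue measure on $J$.

For small $\varepsilon>0$, let $J_\varepsilon$ be the set of points of $J$ at distance at least $6\varepsilon$ from both ends. The next lemma is a random discretization of the kind used in [4] and [12].

**Lemma (5.2).** *Let $\mu$ be admissible, and let $\varepsilon>0$ be small. Then there is a $\delta>0$ such that, for every large enough $R$, there is a set $\Sigma$ of integers in $[\varepsilon R,(b+3\varepsilon)R]$ with the following properties.*

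(1) *We have $|\Sigma|\le(\|\mu\|+\varepsilon)\delta R$.*

(2) *For each integer $v\in RJ_\varepsilon$, at least $(1-\varepsilon)\delta^2R$ ordered pairs $(s,s')\in\Sigma^2$ satisfy $s\pm s'=v$.*

**Proof.** Convolve $\mu$ with a continuous probability density supported in $[\varepsilon,3\varepsilon]$. The result is a continuous function $f\ge0$, supported in $[\varepsilon,b+3\varepsilon]$, with integral $\|\mu\|$. The measure $(f\,dx)^\pm$ is the convolution of $\mu^\pm$ with a probability density supported in $[-6\varepsilon,6\varepsilon]$. So its density is at least $1$ on $J_\varepsilon$.

Set $\delta:=1/\max f$. Put each integer $s$ into $\Sigma$ independently with probability $\delta f(s/R)$. The expected size of $\Sigma$ is $(\|\mu\|+o(1))\delta R$. The expected number of pairs in (2) is at least
$$\delta^2\sum_{s\pm s'=v}f(s/R)f(s'/R).$$
By uniform continuity, this quantity is at least $(1-o(1))\delta^2R$, uniformly in $v\in RJ_\varepsilon$.

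Recall the bounded-differences inequality [14]. Suppose a function of $t$ independent variables changes by at most $2$ when one variable is changed. Then it deviates from its mean by more than $x$ with probability at most $2\exp(-x^2/2t)$. Here there are $O(R)$ such functions, each of $O(R)$ variables, and we allow deviations of order $R$. So (1) and (2) hold with probability tending to $1$.

**Proposition (5.3).** *Let $\mu$ be admissible, and fix $N\ge2$. Then there are sets $S_1,\dots,S_N$ of integers in $[0,bn]$ such that, as $n\to\infty$,*
$$|S_a|\le(\|\mu\|+o(1))\sqrt n,$$
*and such that $S_a\pm S_{a'}$ contains every integer in $nJ$ whenever $a\ne a'$.*

**Proof.** By symmetry, it suffices to treat the pairs with $a<a'$. Fix a small $\varepsilon>0$. We'll then fix large integers $R$ and $\ell$, in that order, and finally let $n\to\infty$. Take $\delta$ and $\Sigma$ from Lemma (5.2), and set $K:=\lfloor(1-\varepsilon)\delta^2R\rfloor$.

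Form a graph whose vertices are the pairs $(a,s)$ with $1\le a\le N$ and $s\in\Sigma$. Given $a<a'$ and an integer $v\in RJ_\varepsilon$, choose $K$ pairs $(s,s')$ with $s\pm s'=v$, and for each of them, draw an edge from $(a,s)$ to $(a',s')$. These $K$ edges form a matching. The matchings so obtained are edge-disjoint, and their number is at most $CK$, where $C$ does not depend on $R$.

So Theorem (4.2) applies when $R$ is large. Fix one of the groups it provides, say $\mathbf Z/m$. We get sets $X_{a,s}\subset[m]$, which we may assume nonempty, and sets $Z^{a,a',v}\subset\mathbf Z/m$ of size at least $(1-\varepsilon)m$. Every element of $Z^{a,a',v}$ is congruent to $x\pm x'$ for some $x\in X_{a,s}$ and $x'\in X_{a',s'}$ with $s\pm s'=v$. Set
$$\Gamma_a:=\{(s,x):s\in\Sigma,\ x\in X_{a,s}\}\quad\text{and}\quad\Delta:=\max_a|\Gamma_a|.$$
Then
$$\Delta\le(1+\varepsilon)|\Sigma|\sqrt{m/K}\le(\|\mu\|+O(\varepsilon))\sqrt{Rm}.\tag{5.3.1}$$
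Here and below, the implied constants depend only on $\|\mu\|$.

Now consider the complete graph on $1,\dots,N$, with the edges $(a,a')$ for $a<a'$. Give the vertex $a$ three variables: $(s,x)\in\Gamma_a$, and $\xi\in[\ell]$, and $\eta\in[\ell]$. Let the edge $(a,a')$ move $(s,x)$ and $\xi$ at $a$, and $(s,x)$ and $\eta$ at $a'$. Its cost is at most $P:=(\Delta\ell+1)^2$. Set
$$G:=\ell^2-2\quad\text{and}\quad F_a:=m(Gs+\xi+\ell\eta)+x.$$

For large $\ell$, Proposition (2.3) applies. Take $p$ to be the largest prime such that $W:=mGp^2$ satisfies $(1+4\varepsilon)RW\le n$. Then $RW\sim n/(1+4\varepsilon)$ as $n\to\infty$. Set
$$S_a^0:=\{p^2F_a(\omega_a(\mathbf u))+m\,h_a(\mathbf u):\mathbf u\in U_a\}.$$
Each element of $S^0_a$ is within $2W$ of $Ws$ for some $s\in\Sigma$. So $S_a^0\subset[0,bn]$ once $\varepsilon R\ge2$. Furthermore, (5.3.1) yields
$$|S_a^0|\le(1+\varepsilon)p(\Delta\ell+1)\le(\|\mu\|+O(\varepsilon))\sqrt n.\tag{5.3.2}$$

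Fix $a<a'$. Call an integer $z$ *good* if, for every integer $v$ with $|v-z/W|\le3$, we have
$$v\in RJ_\varepsilon\quad\text{and}\quad p^{-2}z\bmod m\ \in Z^{a,a',v}.$$
We'll prove that every good $z$ lies in $S_a^0\pm S^0_{a'}$.

Apply Part (2) of Proposition (2.3) to the residue of $m^{-1}z$ modulo $p^2$. We get an integer $z'$, with $|z'|\le4p^2$, and a slice. Write
$$z=p^2Y+mz'\quad\text{and}\quad Y=mY_1+Y_0\text{ with }Y_0\in[m].$$
Then $Y_0\equiv p^{-2}z\pmod m$. It suffices to show that $F_a\pm F_{a'}$ takes the value $Y$ on the slice.

On the slice, the quantity $\vartheta:=(\xi+\ell\eta)\pm(\xi'+\ell\eta')$ runs through $\ell^2$ consecutive integers, say from $\vartheta_0$ to $\vartheta_0+G+1$. All of them are less than $2\ell^2$ in absolute value. Let $v$ be the integer such that
$$\vartheta_0+1\le Y_1-Gv\le\vartheta_0+G.$$
Then $|v-z/W|\le(2\ell^2+5)/G\le3$. So $Y_0$ lies in $Z^{a,a',v}$.

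Hence there are $(s,x)\in\Gamma_a$ and $(s',x')\in\Gamma_{a'}$ such that $s\pm s'=v$ and $x\pm x'=Y_0+\iota m$, where $|\iota|\le1$. The value $\vartheta=Y_1-Gv-\iota$ is available on the slice, and it gives $F_a\pm F_{a'}=Y$. Thus $z\in S_a^0\pm S^0_{a'}$.

Finally, cut $nJ$ at the multiples of $W$. In each piece, except for pieces near the ends of total length $O(\varepsilon n)$, the integers that are not good lie in at most $8\varepsilon m$ classes modulo $m$. So the integers of $nJ$ that are not good lie in a set $H$ of size $O(\varepsilon n)$, which is a union of progressions with difference $m$. The number of these progressions is bounded independently of $n$.

Apply Lemma (4.3) to the nonnegative part of $H$, and for the minus sign, also to that of $-H$. Adjoin the resulting sets to both $S^0_a$ and $S_{a'}^0$. Doing so for all pairs adds $O(N\sqrt{\varepsilon n})$ elements to each set when $n$ is large. Since $\varepsilon$ is arbitrary, the proposition follows from (5.3.2).

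In the last step, we combine the sets $S_a$ with a basis of a cyclic group. Rédei and Rényi [16] used Singer's difference sets in the same way.

**Theorem (5.4).** *Let $\mu$ be admissible. Set $\sigma:=\sqrt2$ for the plus sign, and $\sigma:=1$ for the minus sign. Then there is a set $A$ of integers in $[0,bn]$ such that $A\pm A$ contains $0,1,\dots,n$ and, as $n\to\infty$,*
$$|A|\le(\sigma\|\mu\|+o(1))\sqrt n.$$

**Proof.** Fix $\varepsilon>0$. There are an integer $m$ and a set $X=\{x_1,\dots,x_N\}\subset[m]$ such that $X\pm X$ covers $\mathbf Z/m$ and
$$N\le(\sigma+\varepsilon)\sqrt m\le\varepsilon m.$$
For the plus sign, use Theorem (4.4). For the minus sign, use Singer's theorem [19]: for each prime power $q$, there are $q+1$ residues modulo $q^2+q+1$ whose differences give every residue.

Apply Proposition (5.3) with $n':=\lfloor n/m\rfloor-1$ in place of $n$, and set
$$A_0:=\bigcup_a(mS_a+x_a),$$
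where $mS_a:=\{ms:s\in S_a\}$. Then $A_0\subset[0,bn]$, and
$$|A_0|\le(\sigma+\varepsilon)(\|\mu\|+o(1))\sqrt n.$$

Let $2m\le z\le n-3m$, and suppose $z\equiv x_a\pm x_{a'}\pmod m$ with $a\ne a'$. Then $(z-(x_a\pm x_{a'}))/m$ is an integer in $[0,n']$. So it lies in $S_a\pm S_{a'}$. Hence $z\in A_0\pm A_0$.

Apart from at most $5m$ integers, the rest of $[0,n]$ lies in at most $N$ classes modulo $m$. By Lemma (4.3), we can cover all that remains by adjoining $2\sqrt{\varepsilon n}+o(\sqrt n)$ integers from $[0,n]$. Since $\varepsilon$ is arbitrary, the theorem follows.

## 6. The constants

**(6.1)** *Notation.* Let $s(n)$, $r(n)$, $d(n)$ and $c_s$, $c_r$, $c_d$ be as in the introduction. In the terms of (5.1), the number $c_s/\sqrt2$ is the infimum of $\|\mu\|$ over the admissible $\mu$ for the plus sign with $b=1$. Likewise, $c_r$ is the infimum for the minus sign with $b=1$. Since $\mu^-$ is unchanged when $\mu$ is translated, $c_d$ is the infimum for the minus sign with $b$ arbitrary.

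**Theorem (6.2).** *As $n\to\infty$, we have*
$$\frac{s(n)}{\sqrt n}\to c_s,\qquad\frac{r(n)}{\sqrt n}\to c_r,\qquad\frac{d(n)}{\sqrt n}\to c_d.$$

**Proof.** In each case, Theorem (5.4) shows that the upper limit is at most the stated constant. It remains to bound the lower limits.

Let $A$ be a set realizing $s(n)$ or $r(n)$. Then $A\subset[0,n]$. Denote the unit mass at $x$ by $\delta_x$, and set
$$\mu_n:=\frac1{\sqrt n}\sum_{a\in A}\delta_{a/n}\quad\text{and}\quad\lambda_n:=\frac1n\sum_{z=0}^n\delta_{z/n}.$$
In the two cases, respectively, we have
$$\mu_n^++\frac1n\sum_{a\in A}\delta_{2a/n}\ge2\lambda_n\quad\text{and}\quad\mu_n^-\ge\lambda_n.$$

The masses $\|\mu_n\|=|A|/\sqrt n$ are bounded, by Lemma (4.3). Choose a sequence of $n$ along which they tend to their lower limit, and along which $\mu_n$ converges weakly to a measure $\mu$ on $[0,1]$. Then $\|\mu\|$ is that lower limit. Also, $\mu_n^\pm\to\mu^\pm$ and $\lambda_n\to\lambda$ and $|A|/n\to0$. Hence $\mu^+\ge2\lambda$ in the first case, and $\mu^-\ge\lambda$ in the second. Thus the first two assertions hold.

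Now let $A$ realize $d(n)$. Let $\mu$ be $n^{-1/2}$ times the sum, over $a\in A$, of the uniform probability measures on the intervals $[a/n,(a+1)/n]$. Set $\Lambda(x):=\max(0,1-|x|)$. For $|t|\le1$, the density of $\mu^-$ at $t$ is
$$\sum_{a,a'\in A}\Lambda(nt-a+a')\ \ge\ \sum_{|z|\le n}\Lambda(nt-z)=1.$$
So $d(n)/\sqrt n=\|\mu\|\ge c_d$ for every $n$. Thus the third assertion holds.

**Corollary (6.3).** *Each of $s(n)$, $r(n)$, and $d(n)$ is at most $(\sqrt{8/\pi}+o(1))\sqrt n$.*

**Proof.** We use densities with inverse square-root singularities, as did Schinzel and Schmidt [18] and Barnard and Steinerberger [1] in related problems. For every $t>0$,
$$\int_0^t\frac{dx}{\sqrt{x(t-x)}}=\pi.\tag{6.3.1}$$

First, let $\mu$ have the density $\sqrt{2/(\pi x)}$ on $(0,1]$. Then $\|\mu\|=\sqrt{8/\pi}$. By (6.3.1), the density of $\mu^+$ is equal to $2$ on $(0,1]$. Hence $c_s\le\sqrt{8/\pi}$.

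Second, let $\mu$ have, on $(0,1)$, the density
$$f(x):=\frac1{\sqrt\pi}\max\Bigl(\frac1{\sqrt x},\ \frac1{\sqrt{1-x}}\Bigr).$$
Again $\|\mu\|=\sqrt{8/\pi}$. For $0<t<1$, the density of $\mu^-$ at $t$ is
$$\int_0^{1-t}f(x)f(x+t)\,dx\ \ge\ \frac1\pi\int_0^{1-t}\frac{dx}{\sqrt{x(1-t-x)}}=1.$$
Hence $c_d\le c_r\le\sqrt{8/\pi}$. Theorem (6.2) now yields the assertion.

**Corollary (6.4).** *As $n\to\infty$ through all integers, $\mathbf Z/n$ has an additive basis with at most $(\sqrt{8/\pi}+o(1))\sqrt n$ elements, and a difference basis with at most $(\sqrt{4/\pi}+o(1))\sqrt n$ elements.*

**Proof.** Reduce modulo $n$ a set realizing $s(n)$ and a set realizing $d(\lfloor n/2\rfloor)$, and apply Corollary (6.3).
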